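\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mod}{{\rm Mod}}
\newcommand{\cro}{{\rm cr}}

\title{Bands, windows, and fusion number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that takes three knots $K, K_1, K_2$ in $S^3$ and decides whether $K$ is a band sum of $K_1$ and $K_2$. The knots are arbitrary: in particular they need not be fibered or hyperbolic. The same techniques decide whether a knot is a non-trivial band sum at all.

As a consequence, it is decidable whether a knot bounds a ribbon disc with one band, that is, whether it has fusion number one.
\end{abstract}

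\maketitle

\section*{Introduction}
The main result of this paper is an algorithm that recognizes band sums of knots. A band sum of two unknots is a ribbon knot with one band, so the algorithm also recognizes the knots of fusion number one.

No algorithm is known that decides whether a knot is ribbon, or that computes its fusion number. The difficulty is already present for one band. A knot admits infinitely many band moves, and a search among them does not tell when to stop. Such searches have been very successful in the work of Owens and Swenton \cite{OS} and of Dunfield and Gong \cite{DG}. In the other direction, there are lower bounds on the fusion number from knot Floer homology \cite{JMZ, HKP}.

For \emph{fibered} knots, Agol and Ren \cite{AR}, extending Casson and Long \cite{CL}, decide the weaker property of being strongly homotopy-ribbon in a homotopy $4$-ball. Their algorithm works with the monodromy. For crossing changes in place of bands, Coward and Lackenby \cite{CoLa} classified the unknotting moves of genus one knots, and Lackenby \cite{La} decided splitting number one for a large class of links.

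Our proof starts from the theorem of Gabai \cite{Ga3} and Scharlemann \cite{Sc} that the band lies on a minimal genus Seifert surface $S$ of $K$. The unknown band is then an unknown mapping class of $S$. We replace it by finitely many unknown mapping classes of smaller surfaces, and repeat until only annuli are left.

Each replacement needs a computable bound on a distance in a curve graph. Such a bound exists unless the exterior of the link, cut along the surfaces, is degenerate: it contains an essential sphere, a disc, or a large interval bundle, called a window. The exterior of $K$ is typically degenerate. The core of the paper is Theorem~\ref{core:teo}, which says roughly that the exteriors of $K$ and of the split link cannot both be degenerate, unless one of the unknowns is redundant. Its proof uses Gabai's theorem on the Thurston norm under Dehn filling \cite{Ga2}.

When only annuli are left we have a problem on Dehn fillings. Schmalian \cite{Sch} decides whether one manifold is a filling of another. We must impose two conditions on the same parameters, so we need the whole set of solutions. We get it from an effective version of an argument of Martelli \cite{Mar}.

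The results are stated in Section~\ref{results:section}. Sections~\ref{annuli:section} and~\ref{surfaces:section} study how a link changes under regluing along annuli and along larger surfaces. Theorem~\ref{core:teo} is stated and proved in Section~\ref{bands:section}, and the algorithm is assembled in Section~\ref{algorithm:section}.

\section{Two decidability results} \label{results:section}

\subsection{Band sums}
Knots and links are oriented, and are considered up to orientation-preserving homeomorphism. Let $K_1\sqcup K_2\subset S^3$ be a split link. Join its components by an embedded band that respects the orientations. The band may cross the splitting sphere any number of times. Surgery along it gives a knot, called a \emph{band sum} of $K_1$ and $K_2$.

\begin{teo}\label{main:teo}
There is an algorithm that, given knots $K$, $K_1$, and $K_2$, decides whether $K$ is a band sum of $K_1$ and $K_2$.
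\end{teo}

We call a band sum \emph{non-trivial} if it differs from $K_1\#K_2$. By a theorem of Miyazaki \cite{Mi}, this holds precisely when the band itself is non-trivial.

\begin{teo}\label{prime:teo}
There is an algorithm that decides whether a given knot is a non-trivial band sum of some pair of knots.
\end{teo}

\subsection{Ribbon knots}
The \emph{fusion number} of a ribbon knot is the least number of bands in a ribbon disc. A knot has fusion number one exactly when it is non-trivial and is a band sum of two unknots.

\begin{cor}
There is an algorithm that decides whether a given knot is ribbon with fusion number one.
\end{cor}

\begin{rem}
We give no estimate on the running time. The proof uses in an essential way that there is a single band.
\end{rem}

\subsection{Conventions}
All $3$-manifolds are compact and oriented, and $\nu(\cdot)$ is a regular neighborhood. The \emph{pieces} of a manifold bounded by tori are those of its JSJ decomposition \cite{JS, Jo}. We use the standard algorithms \cite{JT, Ku, Mat} that find prime and JSJ decompositions, Seifert fibrations and hyperbolic structures, that decide whether two links are equivalent, and that list the essential surfaces of bounded Euler characteristic in a hyperbolic piece.

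\section{Regluing along annuli} \label{annuli:section}

Let $\Lambda$ be a possibly empty link in a closed manifold $P$, and let $A_1,\ldots,A_k$ be disjoint annuli in $P\setminus\Lambda$. For $n\in\Z^k$, cut along each $A_i$ and reglue with the $n_i$-th power of the Dehn twist. We get a link $\Lambda(n)\subset P(n)$. We call a subset of $\Z^k$ \emph{linear} if it is a finite union of cosets of subgroups.

\begin{prop}\label{linear:prop}
\begin{enumerate}
\item Given a link $\Lambda_0\subset S^3$, the set of $n$ such that $(P(n),\Lambda(n))\cong(S^3,\Lambda_0)$ is linear and computable.
\item If $\Lambda$ has two components, one can compute a linear set which, among the $n$ with $P(n)\cong S^3$, consists of those for which $\Lambda(n)$ is split.
\end{enumerate}
\end{prop}

The proof follows \cite[Sections 2 and 3]{Mar}, keeping track of the meridians and of the bounds. We argue by induction on $k$, the case $k=0$ being standard. Let $H$ be the exterior of $\Lambda$ and of the cores of the annuli. The exterior of $\Lambda(n)$ is the filling of $H$ along slopes $s_i=\mu_i+n_i\lambda_i$, where $\lambda_i$ is the slope of $A_i$.

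\subsection{Spheres, discs, and annuli}
A prime decomposition of $H$ presents $P(n)$ as a connected sum and $\Lambda(n)$ as a split union, with the parameters distributed among the summands. Since $\Lambda_0$ is a split union in finitely many ways, we may suppose that $H$ is irreducible. We may also suppose that $H$ embeds in $S^3$ in what follows, for otherwise $P(n)$ is never $S^3$.

Suppose that $\lambda_i$ bounds a disc in $H$, or cobounds an annulus with a meridian of $\Lambda$ or with some $\lambda_j$, $j\neq i$. Twisting along it changes $n$ by $e_i$ or by $e_i\pm e_j$ and preserves the link. It then suffices to treat the case $n_i=0$, and induction applies.

Suppose there is no such disc or annulus. We show that, if all $|n_i|$ exceed a computable bound and $P(n)\cong S^3$, then $\Lambda(n)$ is neither $\Lambda_0$ nor split. This leaves finitely many hyperplanes $n_i={\rm const}$, and induction concludes.

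\subsection{Large parameters}
We let all $|n_i|$ tend to infinity, so that $s_i\to\lambda_i$ with $s_i\neq\lambda_i$. The intersection number of $s_i$ with any slopes staying away from $\lambda_i$ then tends to infinity. All the limits below come from this fact and have computable rates.

If $H$ is a solid torus or $T^2\times I$, then $P(n)$ is a lens space of large order. Otherwise each Seifert piece has a planar base with $\chi<0$. Call a filled torus of a Seifert piece \emph{vertical} if its limit slope is the fiber. A vertical torus is filled with a regular fiber, and any other with a singular fiber of large order. By our assumption, if a piece has a vertical torus, no other limit slope or meridian on that piece is the fiber.

\subsubsection{Solid tori}
Suppose a piece $\Sigma\neq H$ fills to a solid torus. It has a vertical torus, and either one singular fiber or one more filled torus. The meridian of the solid torus has coordinate $\pm n_i+O(1)$, so it tends to the fiber of $\Sigma$. We remove $\Sigma$ and regard this meridian as a filling slope. The new torus is not vertical, since adjacent fibrations do not match. We can thus suppose that no proper piece fills to a solid torus.

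\subsubsection{One Seifert piece}
Let $H$ be Seifert. If there is a vertical torus, $P(n)$ is a Seifert manifold with large Euler number, so it is not $S^3$. If there is none and $\Lambda$ is empty, $P(n)$ has at least three singular fibers. If there is none and $\Lambda$ is non-empty, the exterior of $\Lambda(n)$ is irreducible, and its unique fibration has a fiber of large order. Hence $\Lambda(n)\neq\Lambda_0$.

\subsubsection{The general case}
All filled pieces are now irreducible with incompressible boundary, so $\Lambda(n)$ is not split. A filled torus in a hyperbolic piece yields a hyperbolic piece with an arbitrarily short geodesic, with explicit estimates \cite{HK}. A non-vertical filled torus in a Seifert piece yields a singular fiber of large order. Both exclude $\Lambda_0$, so we suppose that all filled tori are vertical.

Call \emph{preferred} the meridians of the link, the fibers of the Seifert pieces with $\chi<0$, and the shortest and second shortest slopes on each cusp of a hyperbolic piece. For $\Lambda_0$ the following numbers take finitely many computable values: the intersection numbers of preferred slopes on the two sides of a JSJ or boundary torus, and the Euler numbers of the Seifert pieces filled along preferred slopes of their neighbors other than the fiber.

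Suppose some pieces fill to $T^2\times I$, and take a maximal chain of them. Each acts as a large power of the twist along its fiber, and consecutive fibers differ. Take a preferred slope at one end, distinct from the first fiber. It is carried to slopes that tend to the last fiber and differ from it. Their intersection number with a preferred slope at the other end, distinct from the last fiber, tends to infinity. So the chain is a neighborhood of a JSJ or boundary torus, and $\Lambda(n)\neq\Lambda_0$.

If there is no such chain, the filled pieces are the pieces of $\Lambda(n)$, and one of the Euler numbers is $\pm n_i+O(1)$. This proves Proposition~\ref{linear:prop}. \qed

\section{Regluing along surfaces} \label{surfaces:section}

\subsection{Curve graphs}
A compact connected oriented surface $Z$ with boundary is \emph{large} if $\chi(Z)<0$ and $Z$ is not a pair of pants. Its \emph{complexity} is $3g-3+|\partial Z|$. Let $d$ be the distance in its curve graph, which is the Farey graph in complexity one. Let $\Mod(Z)$ be the mapping class group relative to the boundary. We fix a base curve $b$ on each large surface and set $|\psi|=d(b,\psi(b))$.

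The next lemma is the first step in the construction of a hierarchy \cite{MM}.

\begin{lemma}\label{expand:lemma}
Given $Z$ and $C$, one can compute finitely many sequences $(Y_1,\ldots,Y_m;g)$ as follows. Each $Y_i\subset Z$ is an annulus or a large essential subsurface of smaller complexity, and $g\in\Mod(Z)$. Every $\psi$ with $|\psi|\leqslant C$ equals $\varphi_1\cdots\varphi_m g$ for one of the sequences, with $\varphi_i$ supported in $Y_i$.
\end{lemma}
\begin{proof}
There are finitely many orbits of curves. The classes supported off a curve $y$ have finite index in its stabilizer, and have finitely many orbits on its neighbors. Following a path from $b$ to $\psi(b)$, we write $\psi$ as a product of at most $C+1$ classes supported off curves in a finite list, alternating with elements of a finite set. Move the latter to the right. Then factor each of the former along the components of the complement of its curve, replacing a pair of pants by three annuli.
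\end{proof}

\begin{lemma}\label{cover:lemma}
If two curves in $Z$ have lifts at distance at most $C$ in a cover of degree at most $q$, their distance is bounded by a computable function of $Z,C,q$.
\end{lemma}
\begin{proof}
Lifting is a quasi-isometric embedding \cite{RS}, with explicit constants if $Z$ has complexity at least two \cite{APT}. For each of the two surfaces of complexity one, fix once and for all a cover $Z_0$ of larger complexity and the constant of \cite{RS} for it. Then lift to a common cover of $Z_0$ and of the given cover, and apply \cite{APT} over $Z_0$.
\end{proof}

\subsection{Templates}
A \emph{template} is a link $\Lambda$ in a closed manifold, together with disjoint large surfaces $Z_1,\ldots,Z_r$ and annuli $A_1,\ldots,A_k$ in its complement. A \emph{value} is a tuple $\psi=(\psi_1,\ldots,\psi_r;n)$ with $\psi_j\in\Mod(Z_j)$ and $n\in\Z^k$. Regluing along all the surfaces and annuli gives a link $\Lambda(\psi)$ with exterior $E(\psi)$.

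The \emph{cut manifold} $W(n)$ is obtained from $E(\psi)$ by removing a thin product $Z_j\times[-1,1]$ around each $Z_j$. It depends only on $n$. Its boundary consists of tori, of the \emph{sides} $Z_j\times\{\pm1\}$, and of the \emph{rims} $\partial Z_j\times[-1,1]$. It is a Dehn filling of a fixed manifold $W$, in which the cores of the $A_i$ are drilled out. We write $2W$ for the double along the sides, which is bounded by tori.

\subsection{Windows} \label{windows:subsection}
Suppose the sides are incompressible. A \emph{window} on a side $F$ is an embedded $I$-bundle whose horizontal boundary is an essential subsurface of the sides having $F$ as a component. The components of its vertical boundary are the \emph{frames}. A window is either \emph{twisted}, or a product joining $F$ to a subsurface $Y$ of another side $F'$. In the second case it has a \emph{holonomy} $h\colon F\to Y$, and it is \emph{full} if $Y=F'$. We use three standard facts.

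\begin{itemize}
\item[(W1)] A non-peripheral curve in a window is not homotopic to a peripheral one, nor to a curve outside the window. Two non-peripheral curves in it are homotopic only if they are so in the window. The same holds for the restriction of a product window to a large subsurface.
\item[(W2)] If the manifold is irreducible and every non-peripheral curve of $F$ is joined by an annulus to another side, then $F$ has a window \cite{JS, Jo}.
\item[(W3)] Every $\varphi\in\Mod(F)$ extends over a product window as $\varphi\times{\rm id}$. Suppose the window goes from a side of $Z_i$ to a side of $Z_j$. If $i\neq j$, we can \emph{absorb} $Z_i$: we delete it and compose $\psi_j$ with $h\psi_i^{\pm1}h^{-1}$, and the link is unchanged. If $i=j$, the window closes up to a mapping torus, and we can change $\psi_i$ so as to conjugate the monodromy by any $\varphi$.
\end{itemize}

\subsection{Short curves}
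Let $Q$ be an essential surface, embedded in a finite cover of a manifold bounded by tori, and let $a$ be a loop in that manifold. The \emph{crossing number} $\cro(Q,a)$ counts, modulo $\langle a\rangle$, the lifts of $Q$ to the universal cover that separate the ends of a fixed lift of $a$.

A non-peripheral simple curve $a$ in a side $F$ is \emph{$c$-short} if
$$\cro(Q,a)\leqslant c\,|\chi(Q)|$$
for every submanifold $U\supset F$ cut off by a possibly empty set of incompressible tori, and every essential $Q$ in a finite cover of $2U$. A side with a product window has no short curve, because the vertical annuli double to tori.

\begin{lemma}\label{short:lemma}
Given $W$, one can compute $c$ as follows. Let $W(s)$ be any filling of the drilled tori that is irreducible with incompressible sides. Then for each side $F$ one of the following holds:
\begin{enumerate}
\item $F$ has a window, and if it is full its holonomy takes the base curve to within distance $c$ of the base curve;
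\item $F$ contains a $c$-short curve within distance $c$ of the base curve.
\end{enumerate}
\end{lemma}
\begin{proof}
Passing to the prime summand containing $F$, we suppose that $W$ is irreducible with incompressible sides. Put the sides in minimal position with the JSJ tori of $2W$. We use induction on the number of tori to be filled, and then on the number of pieces. In particular we may discard finitely many slopes on each torus.

\smallskip\noindent\emph{Exceptional slopes.}
Let a torus $T$ to be filled lie in a Seifert piece $\Sigma$. We discard the fiber. The sides miss $T$, so they meet $\Sigma$ in vertical annuli.

If $\Sigma$ meets a side or contains another boundary torus, then $W$ contains a vertical annulus from $T$ to a side or to another torus. Up to twisting along it, only finitely many slopes meet the fiber at most twice. The twists act on the sides by powers of a fixed Dehn twist, which move the base curves a bounded distance. So induction disposes of these slopes.

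Otherwise, the filled $\Sigma$ has incompressible boundary, unless $\Sigma$ is a cable space that fills to a solid torus. In that case $W(s)$ is a filling of $W\setminus\Sigma$, and induction applies.

In the hyperbolic pieces we fix disjoint cusps and discard the slopes of length at most $4\pi$. For the remaining slopes the hyperbolic pieces stay hyperbolic and all JSJ tori stay incompressible. A Seifert piece that meets a side and whose base has $\chi<0$ still has such a base.

\smallskip\noindent\emph{Choice of the curve.}
If $F$ meets a JSJ torus in a curve that is non-peripheral in $F$, choose such a curve $a$ next to a part of $F$ with $\chi<0$. Otherwise $F$ lies, up to collars, in one piece. If that piece is hyperbolic, let $a$ be the base curve. If it is Seifert, $F$ is horizontal and the sides cut the piece into $I$-bundles. One of them is a window that does not depend on $s$, and (1) holds. It remains to show that $a$ is short, uniformly in $s$.

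\smallskip\noindent\emph{Hyperbolic pieces.}
Suppose $a$ lies in a hyperbolic piece $H$, possibly on its boundary. The filled piece meets $F$ in a part with $\chi<0$, so it is contained in $2U$. Let $Q_1$ be the part of $Q$ over it, in minimal position with its boundary and meeting the filling cores in the least number $m$ of points. Drilling the cores gives an essential surface over $H$, which we pleat. Its area is $2\pi(|\chi(Q_1)|+m)$. Each puncture contributes at least the length of its slope \cite{Ag}, hence at least $4\pi$. Therefore $m\leqslant|\chi(Q)|$ and the area is at most $4\pi|\chi(Q)|$.

Each lift of the pleated surface that meets a fundamental segment of $a$ contains a hyperbolic disc of radius $1$, mapped into the $1$-neighborhood of that segment. This neighborhood projects to $H$ with computably bounded multiplicity. So $\cro(Q,a)$ is at most a computable multiple of the area.

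\smallskip\noindent\emph{Seifert pieces.}
Otherwise $a$ lies on a torus $T$ between two Seifert pieces, with distinct fibers $f$ and $f'$. If one piece is the twisted bundle over the Klein bottle, we take as $f'$ the image of the other fiber $f$ across it. Since $F$ crosses $T$ essentially, $T$ is also a JSJ torus of $2U$, and $f,f'$ are fibers of pieces of $2U$ whose bases have $\chi\leqslant-1/6$. The parts of $Q$ over these pieces are horizontal or vertical. Hence the curves of $Q$ over $T$ meet each of $f,f'$ at most $6|\chi(Q)|$ times in total. As $a$ is a fixed rational combination of $f$ and $f'$, we are done.
\end{proof}

\subsection{Large distances}
The next result is in the spirit of the distance bounds of \cite{Ha, BS, Li}. The averaging over punctures is also used in \cite{MSTW}.

\begin{prop}\label{distance:prop}
Given a template and integers $q,e$, one can compute $C$ as follows. Suppose $W(n)$ is irreducible, with incompressible sides and no window, and $|\psi_j|>C$ for all $j$. Then:
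\begin{enumerate}
\item $E(\psi)$ is irreducible;
\item if $U\subset E(\psi)$ is cut off by incompressible tori disjoint from the $Z_j$, every essential surface with $|\chi|\leqslant e$ in a cover of $U$ of degree at most $q$ can be isotoped off the lifts of the $Z_j$.
\end{enumerate}
\end{prop}
\begin{proof}
Every side has a $c$-short curve near its base curve. Let $Q$ be an essential sphere for (1), or a surface as in (2) once (1) is known. Among all essential spheres, or within the isotopy class, minimize first the number $m$ of points where $Q$ meets the lifts of the $\partial Z_j$, and then the number of lifts of the $Z_j$ that it meets. Suppose it meets some; a sphere must, since $W(n)$ is irreducible.

Drill the lifts of the $\partial Z_j$. The resulting manifold is irreducible and bounded by tori, and by minimality the punctured surface $Q_0$ is essential. We make it meet the lifts of the $Z_j$ in essential arcs and curves, with one arc ending at each puncture. Cutting along them gives an incompressible surface $Q_1$, whose double has $|\chi|=2|\chi(Q_0)|\leqslant2(e+m)$.

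We boundary compress $Q_1$ along the sides as long as possible, pushing into the removed products any annuli parallel into a side. There are at most $e+m$ compressions. Each is realized by an isotopy of $Q_0$, and replaces the arcs and curves on one side by disjoint ones. The arcs remain essential, since each is homotopic to an arc of $Q_0$ joining distinct punctures.

The final surface $Q_2$ has an incompressible double. In the universal cover, a lift of this double meets a lift of a side in at most one line. Hence $\partial Q_2$ meets the preimage of the short curve of each side in at most $2c(e+m)$ points, after tightening.

Suppose $m>0$. Some lift $Z'$ of some $Z_j$ carries at least $m/rq$ punctures. To each of them assign a cost: the number of compressions that change one of its two arcs, plus the intersections of its two final arcs with the lifted short curves. A compression involves at most four punctures, so the total cost is at most $(4+8c)(e+m)$. Some puncture therefore costs at most $(4+8c)(e+1)rq$. Its two arcs were initially identified by the gluing. So the lifted short curves of the two sides, identified by the gluing, are at bounded distance in the arc and curve graph of $Z'$, and hence in its curve graph.

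Suppose $m=0$, and let $Z'$ be a lift that meets $Q$. At every stage both sides of $Z'$ carry a non-peripheral curve. Otherwise we could isotope $Q$ off $Z'$ without making it meet a new lift. There are at most $e$ compressions, so the same conclusion holds.

In both cases Lemma~\ref{cover:lemma} gives a computable bound on $|\psi_j|$. We take $C$ larger than this bound.
\end{proof}

\subsection{Knot exteriors}
Fix a non-trivial knot $K\subset S^3$. A value is \emph{taut} if $\Lambda(\psi)$ is $K$ and each $Z_j$ is isotopic in $E(\psi)$ to an essential subsurface of a minimal genus Seifert surface. The $Z_j$ are then $\pi_1$-injective, so $W(n)$ is irreducible with incompressible sides.

We recall that the Thurston norm does not change if singular surfaces are allowed \cite[Corollary 6.18]{Ga1}.

\begin{lemma}\label{taut:lemma}
For a taut value, no side has the same oriented boundary as a union of annuli in $W(n)$. In particular there is no twisted window.
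\end{lemma}
\begin{proof}
Otherwise we could replace a subsurface with $\chi<0$ of a minimal genus Seifert surface by annuli, and get a singular Seifert surface of smaller norm.
\end{proof}

\begin{prop}\label{two:prop}
Given a template with $r\geqslant1$, one can compute $C$ such that for every taut value one of the following holds:
\begin{enumerate}
\item $|\psi_j|\leqslant C$ for some $j$;
\item $W(n)$ has a full window;
\item $W(n)$ has two windows with no side in common.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose first that there is no window. Each piece of the exterior of $K$ has a finite cover whose fundamental group is that of a compact special cube complex. This is clear for Seifert pieces and is a theorem of Wise \cite{Wi} for hyperbolic ones. We find the cover, the complex, and the isomorphism by enumeration. Each hyperplane gives an action on a tree, and every non-trivial element is hyperbolic in one of them. Pulling back the hyperplanes and compressing, we get finitely many essential surfaces in the cover, such that no non-trivial loop can be homotoped off each of them. Let $q$ and $e$ bound the degrees and the Euler characteristics.

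If all $|\psi_j|$ are large, Proposition~\ref{distance:prop} lets us isotope the JSJ tori off the $Z_j$. A second application lets us isotope each of the above surfaces off the lifts of the $Z_j$. This is absurd, since $Z_1$ is $\pi_1$-injective. So (1) holds.

In general we use induction on $r$. Suppose there are windows, but none is full. Choose a side $F$ of maximal complexity having a window $\Omega$, ending in $Y\subset F'$. The side $F'$ has larger complexity, so it has no window, and it contains a short curve $a$. The vertical annuli of $\Omega$ double to tori, so $a$ can be isotoped off $Y$. Absorbing the surface $Z_i$ of $F$ composes one of the other $\psi_j$ with a class that fixes $a$, and changes $|\psi_j|$ by at most $2c$.

Apply induction to the resulting taut value. Case (1) gives (1). In the new cut manifold $Z_i$ lies in a collar of $F'$, so a window that does not involve $F'$ is also a window of $W(n)$, and with $\Omega$ it gives (3). The only case left is a full window joining $F'$ to a side $F''$. It contains $Z_i$ in a level. So the side of $Z_i$ opposite to $F$ has a window ending in $F''$, and (3) holds again.
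\end{proof}

\section{Bands} \label{bands:section}

\subsection{Solutions}
We keep the non-trivial knot $K$ fixed. A \emph{banded template} is a template whose link $\Lambda$ is a knot, together with a disc $D$ that misses the surfaces and annuli and meets $\Lambda$ transversely in two points of opposite signs. Smoothing $\Lambda$ along $D$ gives a two-component link $L$. This is the band move along an arc in $D$ joining the two points, and every orientation-preserving band move on a knot has this form.

A \emph{solution} is a taut value such that $L(\psi)$ is a split link $K_1\sqcup K_2$ with $K\neq K_1\#K_2$. Given a solution, let $N$ and $M$ be the cut manifolds for $\Lambda$ and for $L$. They have the same sides. A \emph{common window} is a pair of product windows in $N$ and $M$, on the same side and with isotopic holonomies.

\begin{teo}\label{core:teo}
Consider a solution with no common window. Suppose $N$ has a full window, or two windows with no side in common. Then $M$ is irreducible, its sides are incompressible, and it has no window.
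\end{teo}

The rest of this section contains the proof.

\subsection{The crossing circle} \label{circle:subsection}
Let $\beta=\partial D$ and let $X$ be the exterior of $\beta$ in $N$. As in \cite{ST}, we compare $N$ with the $0$-filling $M'$ of $X$ along $\beta$. The punctured disc $D$ caps off to an annulus $\hat D\subset M'$, and cutting $M'$ along $\hat D$ gives $M$. The annulus $\hat D$ is meridional, hence $\pi_1$-injective.

If the punctured $D$ compressed in the exterior of $K\cup\beta$, the core of the band would lie on a sphere meeting $K$ twice, and we would have $K=K_1\#K_2$. So it is incompressible. It follows that $K\cup\beta$ is not split and that $X$ is irreducible.

\begin{lemma}\label{X:lemma}
If there is no common window, then $X$ has no window.
\end{lemma}
\begin{proof}
A window of $X$ is one of $N$, so it is a product. After removing trivial circles, the punctured $D$ meets it in incompressible surfaces with boundary on the frames. A pair of pants has no large essential subsurface, so these are annuli parallel into the frames. We can thus isotope the window off $D$, and it is then common.
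\end{proof}

\subsection{Norms}
Let $V$ be irreducible and boundary irreducible, bounded by at least two tori. Let $T$ be one of them and $z\in H_2(V,\partial V\setminus T)$. We need two theorems on the fillings of $T$.

\begin{itemize}
\item[(G)] At most one filling decreases the Thurston norm of $z$ (Gabai \cite[Corollary 2.4]{Ga2}).
\item[(BT)] If an irreducible and boundary irreducible filling decreases it, every other filling is irreducible or has a lens space summand (Baker and Taylor \cite[Theorem 4.1]{BT}, building on work of Scharlemann).
\end{itemize}

Given disjoint essential curves on the sides, let $B\subset\partial X$ be the union of their annular neighborhoods, the rims, and $\partial\nu(K)$. The curves will always be the boundaries of the classes under discussion. Let $V$ be the double of $X$ along the part of the sides outside $B$. Filling the first copy of $\partial\nu(\beta)$ gives $V_N\supset N$ and $V_M\supset M'$. For $z\in H_2(X,B)$, let $x(z)$, $x_N(z)$, $x_M(z)$ be its Thurston norms in $V$, $V_N$, $V_M$. By (G),
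\begin{equation}\label{max:eqn}
x(z)=\max\{x_N(z),x_M(z)\}.
\end{equation}

The number $x(z)$ is realized by an embedded surface in $X$. Indeed, folding $V$ onto $X$ gives a singular one. Double it along $B$, apply \cite[Corollary 6.18]{Ga1} to the resulting closed class, and take the smaller half of an embedded representative. We discard spheres and discs, which are trivial in $X$, and cap off cancelling boundary curves with annuli. We call the result a \emph{minimal surface} for $z$.

An annulus or disc in $N$ or $M$ with boundary on the sides determines a class in $H_2(X,B)$ with the same boundary. In $N$, it has zero intersection number with $\beta$, because its boundary misses $D$. In $M$, we first subtract a multiple of $\hat D$. The class has norm zero in the corresponding filling.

\begin{lemma}\label{additive:lemma}
Let $Y,Y'$ be unions of essential subsurfaces of the sides, with disjoint interiors or with $Y'\subset Y$. If $x_N[Y]=x_M[Y']=0$, then $x[Y]=0$ or $x[Y']=0$.
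\end{lemma}
\begin{proof}
Set $z=[Y]\mp[Y']$, with the upper sign in the disjoint case. A minimal surface for $z$ is the jump locus of an integer function on $X$ that equals $1_Y\mp1_{Y'}$ on the sides. Two of its level surfaces represent $[Y]$ and $\mp[Y']$ in $V$. Hence $x(z)=x[Y]+x[Y']$. But $x_N(z)\leqslant x[Y']$ and $x_M(z)\leqslant x[Y]$, and we conclude by (\ref{max:eqn}).
\end{proof}

Suppose $x_N(\sigma)=0<x(\sigma)$, and let $z$ be any class. For large $m$ we have $x_N(m\sigma+z)<x(m\sigma+z)$. By (\ref{max:eqn}), a minimal surface for $m\sigma+z$ then minimizes the norm in $V_M$. The same holds with $N$ and $M$ exchanged. This is the basis of the next two lemmas.

\begin{lemma}\label{disc:lemma}
Let $x_N(\sigma)=0<x(\sigma)$. Let $\delta$ be an essential curve on a side, disjoint from $\partial\sigma$ and not joined to $\partial\sigma$ by an annulus in $N$. Then $\delta$ bounds no disc in $M$.
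\end{lemma}
\begin{proof}
Otherwise let $z$ be the class of the disc, and take a minimal surface for $m\sigma+z$. Its component containing $\delta$ is not an annulus, so it has $\chi<0$. Cap this component with the disc, and add an oppositely oriented copy of the disc. This gives a singular representative of smaller norm in $V_M$, a contradiction.
\end{proof}

\begin{lemma}\label{annulus:lemma}
Suppose the sides are incompressible in $M$, and let $x_N(\sigma)=0<x(\sigma)$. Let $\Omega$ be a product window of $M$ that misses $\partial\sigma$, and whose fibers have zero intersection number with $\sigma$. Then $X$ has a window. The same holds with $N$ and $M$ exchanged.
\end{lemma}
\begin{proof}
Let $z$ be the class of a non-peripheral vertical annulus $A\subset\Omega$, and let $H$ be a minimal surface for $m\sigma+z$. It minimizes the norm in $V_M$, so its components other than tori are incompressible there. We remove the trivial circles of its intersection with the frames. This does not change the topological type of any component with boundary. Ignoring spheres, the frames now cut $H$ into parts with $\chi\leqslant0$.

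By hypothesis the circles on each frame cancel in pairs. Replace $H\cap\Omega$ by $A$ and by annuli along the frames. The class is unchanged, because $H_2(\Omega)=0$. By minimality, $H\cap\Omega$ consists of annuli and tori. The annulus containing one end of $A$ cannot end on a frame, so it ends at the other end of $A$.

Thus the original $H\subset X$ has an annulus component with boundary $\partial A$. This holds for every $A$, and (W2) concludes.
\end{proof}

\subsection{Pairs of windows}
From now on there is no common window. Let $\Omega$ be a window of $N$. By Lemma~\ref{X:lemma} and (W2), it contains a non-peripheral vertical annulus $A$ whose ends are not joined by an annulus in $X$. The class $\tau_\Omega$ of $A$ satisfies
$$x_N(\tau_\Omega)=0<x(\tau_\Omega).$$
In this subsection we suppose that the sides are incompressible in $M$, and we let $\Omega'$ be a window of $M$ on a side $F$.

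\begin{lemma}\label{disjoint:lemma}
The windows $\Omega$ and $\Omega'$ have a side in common.
\end{lemma}
\begin{proof}
Suppose not. We show that $X$ has a window, against Lemma~\ref{X:lemma}.

If $\Omega'$ is twisted, set $\rho=[F]$. Then $x_M(\rho)=0$, and $x(\rho)>0$ by Lemma~\ref{taut:lemma}. If $\Omega'$ is a product and $F$ is planar, choose a non-peripheral curve $\delta\subset F$ that is not joined to its image by an annulus in $X$. Let $Y$ be one half of $F$ cut along $\delta$, and set $\rho=[Y\times\partial I]$. Again $x_M(\rho)=0$. Moreover $x(\rho)>0$, since by (W1) in $M'$ an annulus from $\delta$ to $\partial\rho$ could only end at the image of $\delta$. In both cases the fibers of $\Omega$ have zero intersection with $\rho$, and Lemma~\ref{annulus:lemma} applies to $\rho$ and $\Omega$.

Suppose finally that $\Omega'$ is a product and $F$ has positive genus. In $S^3$, the intersection $A\cap\Omega'$ is a planar surface with boundary on the frames. It must project to $F$ with degree zero, so the fibers of $\Omega'$ have zero intersection with $A$. Now $\tau_\Omega$ agrees with $A$ outside the ball $\nu(D)$, and $H_2(\nu(D),L\cap\nu(D))=0$. So the fibers also have zero intersection with $\tau_\Omega$, and Lemma~\ref{annulus:lemma} applies to $\tau_\Omega$ and $\Omega'$.
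\end{proof}

\begin{lemma}\label{one:lemma}
Suppose $\Omega'$ is a product. Then $\Omega$ and $\Omega'$ cannot have exactly one side in common if one of them covers that side entirely.
\end{lemma}
\begin{proof}
Otherwise they restrict to products that join a large subsurface $Y$ to $Y_N$ in $N$ and to $Y_M$ in $M$, with $Y,Y_N,Y_M$ in three distinct sides.

If $Y$ has positive genus, take a non-separating curve $\gamma\subset Y$ and the vertical annulus over it in $N$. Its intersection in $S^3$ with the product from $Y$ to $Y_M$ is a homology between $\gamma$ and peripheral curves. This is absurd.

If $Y$ is planar, cut it along a non-peripheral curve $\gamma$ into $Y^1$ and $Y^2$. We have $x_N[Y^1\cup Y^1_N]=x_M[Y^2\cup Y^2_M]=0$. By Lemma~\ref{additive:lemma}, one of the two classes is represented in $X$ by annuli and tori. In the first case an annulus in $X$ joins $\gamma$ to $\partial Y$ or to $Y_N$, against (W1) in $M'$. In the second it joins $\gamma$ to $\partial Y$ or to $Y_M$, against (W1) in $N$.
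\end{proof}

\subsection{Full windows}
We no longer suppose that the sides are incompressible in $M$.

\begin{lemma}\label{full:lemma}
Let $\Omega$ be a full window of $N$, between $F$ and $F'$. Then all sides are incompressible in $M$, and no window of $M$ has its horizontal boundary in $F\cup F'$.
\end{lemma}
\begin{proof}
By (W1), Lemma~\ref{disc:lemma} applies with $\tau_\Omega$ to the curves on the other sides and to the peripheral curves of $F\cup F'$. Set $\sigma=[F\cup F']$. The frames show that $x_N(\sigma)=0$.

\smallskip\noindent\emph{Suppose $x(\sigma)>0$.}
Lemma~\ref{disc:lemma} applies with $\sigma$ to the non-peripheral curves of $F\cup F'$, so all sides are incompressible. A twisted window of $M$ on $F$ or $F'$ contradicts Lemmas~\ref{additive:lemma} and~\ref{taut:lemma}. A product window between $F$ and $F'$, slightly shrunk, misses $\partial\sigma$, and its fibers cross $\sigma$ twice with opposite signs. This contradicts Lemmas~\ref{annulus:lemma} and~\ref{X:lemma}.

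\smallskip\noindent\emph{Suppose $x(\sigma)=0$.}
There is a union $G\subset X$ of annuli with boundary $\partial F\cup\partial F'$. Every curve on $G$ has linking number zero with $K$. So no circle of $G\cap D$ separates the two punctures, and we can shrink $D$ until it misses $G$.

We can isotope $\Omega$ in $N$ off the interior of $G$, since incompressible annuli in $\Omega$ with boundary on the frames are parallel into them. The frames and $G$ then form disjoint tori. Each bounds in $S^3$ a region $U_i$ on the side opposite to $\Omega$. The union of $\Omega$ and the $U_i$ is bounded by $F\cup F'\cup G$. If it missed $K$ it would miss $D$, and $\Omega$ would be common. So we may suppose $K\subset U_1$.

The torus $T=\partial U_1$ carries a curve of $\partial F$, and separates $K$ from $F$. Since $F$ is $\pi_1$-injective in the exterior of $K$, the torus is incompressible there. Hence $U_1$ is a solid torus.

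We claim that the curves of $\partial F$ on $T$ are not meridians of $U_1$. Otherwise $K$ has winding number zero in $U_1$. Let $S$ be a minimal genus Seifert surface containing an isotopic copy of $F$, in minimal position with $T$. The curves $S\cap T$ cancel in pairs, so the part of $S$ outside $U_1$ can be replaced by annuli. By minimality it consists of annuli. But the non-abelian group $\pi_1(F)$ is conjugate both into $\pi_1(S)$ and into the outside of $U_1$, and hence into a component of that part. This proves the claim.

Let $P$ be the whole of $S^3$, cut only along the one or two surfaces that carry $F$ and $F'$. It is obtained by gluing $U_1$ to a part of the exterior of $K$ along annuli, which are $\pi_1$-injective on both sides by the claim. So $F$ and $F'$ are incompressible in $P$, and hence in $M\subset P$.

Finally, take a window of $M$ with horizontal boundary in $F\cup F'$. By (W1) in $P$, it carries each oriented non-peripheral curve to one that is homotopic to it in $\Omega$. A homeomorphism of a large surface that fixes all such oriented curves is isotopic to the identity. So the window is not twisted, and has the same holonomy as $\Omega$. It is then common, a contradiction.
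\end{proof}

\subsection{Proof of Theorem~\ref{core:teo}}
Suppose $N$ has a full window. By Lemma~\ref{full:lemma} the sides are incompressible in $M$. Lemmas~\ref{disjoint:lemma}, \ref{one:lemma}, and~\ref{full:lemma} together exclude every window of $M$.

Suppose $N$ has two windows $\Omega_1,\Omega_2$ with no side in common. Each side is avoided by some $\Omega_i$, so it is incompressible in $M$ by Lemma~\ref{disc:lemma} and (W1). By Lemma~\ref{disjoint:lemma}, a window of $M$ on a side $F$ shares a side with each $\Omega_i$. So it is a product, and it shares exactly the side $F$ with one of them. This contradicts Lemma~\ref{one:lemma}.

It remains to prove that $M$ is irreducible. The filling $V_N$ is irreducible and boundary irreducible, and it decreases the norm of $\tau_\Omega$ for any window $\Omega$ of $N$. The manifold $V_M$ is made of submanifolds of $S^3$ glued along incompressible surfaces, so its fundamental group is torsion-free. By (BT) it is irreducible. A sphere in $M$ thus bounds a ball in $V_M$. The gluing surfaces miss the sphere and reach $\partial V_M$, so the ball lies in $M$. \qed

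\section{The algorithm} \label{algorithm:section}

\subsection{The first templates}
Let $K$ be non-trivial. We say that a family of banded templates \emph{realizes} a link if that link is $L(\psi)$ for a solution of one of them.

\begin{lemma}\label{Seifert:lemma}
One can compute a finite set of Seifert surfaces that contains every minimal genus one, up to homeomorphism of $(S^3,K)$.
\end{lemma}
\begin{proof}
Put a minimal genus surface $S$ in minimal position with the JSJ tori. The annuli among its parts are vertical in Seifert pieces, and adjacent fibrations do not match. So each intersection curve borders a part with $\chi<0$, and there are at most $3|\chi(S)|$ curves.

In a hyperbolic piece there are finitely many possible parts. A horizontal part in a Seifert piece minimizes the norm, so it is determined by its homology class, which is the restriction of $[S]$. The vertical parts are finitely many up to homeomorphisms of the piece that fix its boundary. Finally, the parts can be joined in finitely many ways up to twists along the tori.
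\end{proof}

\begin{prop}\label{start:prop}
One can compute a finite family of banded templates that realizes every $K_1\sqcup K_2$ of which $K$ is a non-trivial band sum.
\end{prop}
\begin{proof}
Let $D$ be a disc along which $K$ smooths to $K_1\sqcup K_2$. As in Subsection~\ref{circle:subsection}, the exterior of $K\cup\partial D$ is irreducible. Its $0$-filling is reducible and lies in $S^2\times S^1$, so it has no lens space summand. By (BT), some minimal genus Seifert surface $S$ misses $\partial D$; this is the theorem of Gabai and Scharlemann \cite{Ga3, Sc}. The intersection $S\cap D$ contains an arc $\alpha$ joining the two punctures, and we shrink $D$ to a thin neighborhood of $\alpha$.

We may take $S$ from the list of Lemma~\ref{Seifert:lemma}. Let $Z$ be $S$ minus a collar. Up to isotopy, $\alpha=\varphi(\alpha_0)$ with $\varphi\in\Mod(Z)$ and $\alpha_0$ in a finite list. Take the template formed by $K$, a thin disc transverse to $S$ along $\alpha_0$, and two parallel copies of $Z$, one on each side of $S$. Regluing them by $\varphi$ and $\varphi^{-1}$ gives a solution.
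\end{proof}

\subsection{Simplifying a template}

\begin{prop}\label{step:prop}
Given a banded template with $r\geqslant1$, one can compute finitely many banded templates that realize every link realized by it. Each is obtained by replacing one large surface with finitely many annuli and large surfaces of smaller complexity, possibly none.
\end{prop}
\begin{proof}
We compute $C$ such that every solution can be changed, without changing $L(\psi)$, into one with $|\psi_j|\leqslant C$ for some $j$. This suffices. For each $j$ and each sequence $(Y_1,\ldots,Y_m;g)$ of Lemma~\ref{expand:lemma}, we reglue $Z_j$ permanently by $g$ and place the $Y_i$ in parallel copies of $Z_j$. The solution gives a solution of one of these templates.

Suppose there is no common window. By Proposition~\ref{two:prop}, either some $|\psi_j|$ is bounded or Theorem~\ref{core:teo} applies. In the second case we use Proposition~\ref{distance:prop} for the link $L$. Since $L(\psi)$ is split, some $|\psi_j|$ is bounded.

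Suppose there is a common window. The changes in (W3) depend only on the holonomy, so they preserve both links, and they preserve tautness. If the window joins distinct surfaces, we can make one $\psi_j$ trivial.

Otherwise it joins the two sides of some $Z_j$, and closes up to a mapping torus in the exterior of $K$, with monodromy $f$. We claim that $f$ moves some curve a computably bounded distance. If $f$ is reducible, take a reducing curve. If it is periodic, take a systole of an invariant hyperbolic metric.

If $f$ is pseudo-Anosov, the boundary tori of the mapping torus are incompressible. Indeed a compressible one would bound a solid torus on the outside, and since $Z_j$ is $\pi_1$-injective a power of $f$ would be inner. The mapping torus is thus a hyperbolic piece of the exterior of $K$. We can list its fibers of Euler characteristic $\chi(Z_j)$ and their monodromies, and the claim follows.

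There are finitely many orbits of curves, so some conjugate of $f$ moves the base curve a bounded distance. So does the holonomy, by Lemma~\ref{short:lemma}. By (W3) we can therefore make $|\psi_j|$ bounded.
\end{proof}

\subsection{Proof of Theorems~\ref{main:teo} and~\ref{prime:teo}}
The unknot is not a non-trivial band sum, because the genus is superadditive \cite{Ga3, Sc}. So let $K$ be non-trivial.

Start with the templates of Proposition~\ref{start:prop} and apply Proposition~\ref{step:prop} repeatedly. The multiset of complexities of the large surfaces decreases at each step, and the branching is finite, so the process stops. We get a finite family of banded templates having only annuli. It realizes every $K_1\sqcup K_2$ of which $K$ is a non-trivial band sum. Conversely, if a value of any banded template gives the knot $K$ and the link $K_1\sqcup K_2$, then $K$ is a band sum of $K_1$ and $K_2$.

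For Theorem~\ref{main:teo}, we first test whether $K=K_1\#K_2$. If not, we use Proposition~\ref{linear:prop} to compute for each final template the linear sets
$$\{n\ |\ \Lambda(n)\cong K\}\qquad{\rm and}\qquad\{n\ |\ L(n)\cong K_1\sqcup K_2\}.$$
The answer is positive precisely when they intersect for some template.

For Theorem~\ref{prime:teo}, we list the finitely many ways of writing $K=J_1\#J_2$. We ask whether some final template has a value $n$ such that $\Lambda(n)\cong K$, the link $L(n)$ is split, and $L(n)$ is none of the links $J_1\sqcup J_2$. By Proposition~\ref{linear:prop}, this asks whether a computable Boolean combination of linear sets is non-empty. That is a sentence of Presburger arithmetic, and is therefore decidable. \qed

\end{document}
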